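\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}

\title{Hessians of distance functions under a lower Ricci bound}
\author{Claude}
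\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, on a noncollapsed manifold with Ricci curvature bounded below, the Hessian of a distance function is a measure of uniformly bounded mass, and that its positive part is bounded in $L^q$ for every $q<2$. The threshold $2$ is optimal and noncollapsing is necessary. We also show that from dimension four onwards the same hypotheses do not bound the curvature tensor in $L^1$.
\end{abstract}
\maketitle

\section{Introduction}
Much of comparison geometry is a study of the second derivatives of distance functions. A lower bound on the sectional curvature bounds their Hessians from above, and therefore makes them measures of controlled mass. A lower bound on the Ricci curvature does the same for the trace, but says nothing pointwise about the other components. One may still hope that these are controlled on average. Let $(M^n,g)$ be a complete Riemannian manifold, $n\ge2$, with
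\begin{equation}\label{eq:hyp}
 \Ric\ge-(n-1),\qquad \vol B_1(p)\ge v>0,
\end{equation}
and let $d_p$ be the distance from $p$. With all bounds depending only on $n$ and $v$, we ask:
\begin{center}
$(Q_1)$\quad\textit{Is the total variation of $\nabla^2d_p$ on $B_1(p)$ bounded?}
\end{center}
\begin{center}
$(Q_2)$\quad\textit{Is $\nabla^2d_p\le\Theta g$ for a function $\Theta$ which is bounded in $L^q(B_1(p))$, for some $q>1$?}
\end{center}
\begin{center}
$(Q_3)$\quad\textit{Is the curvature tensor bounded in $L^1(B_1(p))$?}
\end{center}

On a fixed manifold $\nabla^2d_p$ is a measure, described in detail by Mantegazza, Mascellani and Uraltsev \cite{MMU}, but the usual bound on its mass involves the sectional curvature. Under a lower Ricci bound, the closest result to $Q_1$ that we know is the estimate of Colding and Naber \cite{CoN}: on the part of a minimising geodesic at distance at least $\delta$ from its endpoints, the integral of $|\nabla^2d_p|^2$ is $O(1/\delta)$. This falls logarithmically short of an $L^1$ bound at the cut locus. We have not seen $Q_1$ or $Q_2$ recorded as a formal conjecture, but the absence of such estimates is a familiar obstacle. It is the reason why distance functions are replaced by harmonic or parabolic approximations in \cite{CC96,CoN,Deng}, and Gigli and Tamanini \cite[Section 1]{GT} point to the lack of second order estimates for the Hamilton--Jacobi equation when they replace Kantorovich potentials by entropic ones. On singular spaces with a lower Ricci bound, Hessians of convex functions are measures \cite{BG}, but distance functions need not be semiconcave there.

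$Q_3$ is the version for the full curvature tensor of the noncollapsed Yau conjecture \cite[Conjecture 2.18]{Naber}, which concerns the scalar curvature. Jiang and Naber bounded $\Ric$ in $L^q$ for $q<1$, see \cite[Theorem 2.17]{Naber}. The $L^1$ bound was recently obtained by Jiang and Liu \cite{JL} for K\"ahler manifolds and by Xu \cite{Xu} when $\Ric\ge0$. A positive answer to $Q_3$ would settle $Q_1$, by the second variation formula and Fubini's theorem.

We show that $Q_1$ and $Q_2$ have positive answers, although $Q_3$ does not. Our main result covers squared distances from points and from sets, as well as Kantorovich potentials.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:hyp}, and let $R\ge1$ and $1\le q<2$. Given a nonempty set $Y\subset B_R(p)$ and a bounded function $f:Y\to\R$, put
\[
 u(x)=\inf_{y\in Y}\Big(\tfrac12d(x,y)^2+f(y)\Big).
\]
Then there is a function $\Theta\ge0$ such that $\nabla^2u\le\Theta g$ on $B_R(p)$ in the sense of distributions, and
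\[
 \|\Theta\|_{L^q(B_R(p))}+|\nabla^2u|(B_R(p))\le C(n,v,R,q).
\]
\end{theorem}

\begin{corollary}\label{cor:dist}
Assume \eqref{eq:hyp} and let $1\le q<2$. Then $|\nabla^2d_p|(B_1(p))\le C(n,v)$, and $\nabla^2d_p\le\Theta g$ on $B_1(p)$ with $\|\Theta\|_{L^q(B_1(p))}\le C(n,v,q)$.
\end{corollary}

Apart from the endpoint $q=2$, which we leave open, the range of exponents is optimal. The volume bound is needed even if integrals are replaced by averages.

\begin{proposition}\label{prop:sharp}
\leavevmode
\begin{enumerate}
\item If $n\ge3$, Theorem \ref{thm:main} fails for every $q>2$.
\item The ratio $|\nabla^2d_p^2|(B_1(p))/\vol B_1(p)$ is unbounded among complete pointed five-manifolds with $\Ric\ge0$.
\end{enumerate}
\end{proposition}

Finally, $Q_3$ fails even for metrics which are very close to a flat one.

\begin{theorem}\label{thm:curv}
Let $n\ge4$. There are smooth metrics $g_N$ on the torus $\R^n/\mathbb Z^n$, converging in $C^1$ to the flat metric, such that $\Ric_{g_N}\ge-o(1)$ and $\int|\Rm_{g_N}|\to\infty$.
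\end{theorem}

Theorem \ref{thm:main} is proved in Sections \ref{sec:analytic} and \ref{sec:proof}. In Section \ref{sec:limit} we deduce that the Hessian of the squared distance is a measure on noncollapsed Ricci limit spaces. The counterexamples are in Section \ref{sec:examples}.

\subsection{Notation and conventions}
We write $\nabla^2$ for the Riemannian Hessian, $\lambda_{\max}$ for the largest eigenvalue, and $|E|$ for the Lebesgue measure of $E\subset\R^n$. The letter $C_n$ denotes a constant depending only on the dimension. The constants implicit in $\lesssim$ may also depend on the fixed parameters of the statement being proved.

The \emph{Gram matrix} of a map $h$ with values in $\R^n$ is $G^{ij}=\langle\nabla h^i,\nabla h^j\rangle$. A \emph{harmonic chart} is a harmonic map to $\R^n$ which is a diffeomorphism onto its image. In such a chart $G$ is the inverse of the metric and $\Delta_g=G^{ij}\partial_i\partial_j$.

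Besides volume and Laplacian comparison, we use four standard facts on balls $B_r$, $r\lesssim1$, of a complete manifold with $\Ric\ge-(n-1)$:
\begin{itemize}
\item there are smooth cutoffs between concentric balls with $r|\nabla\chi|+r^2|\Delta\chi|\lesssim1$ \cite[Theorem 6.33]{CC96};
\item the scale-invariant $L^2$ Poincar\'e inequality holds \cite{Buser};
\item for harmonic $w$, the supremum of $|\nabla w|^2$ on $B_{r/2}$ is at most a constant times its mean on $B_r$ \cite{LS};
\item $\sup_{B_{r/2}}|\nabla w|\lesssim r^{-1}\operatorname{osc}_{B_r}w+r\|\Delta w\|_{L^\infty(B_r)}$ \cite{Jiang}.
\end{itemize}
Two deeper results, from \cite{ChN} and \cite{CJN}, are stated in the proof of Lemma \ref{lem:cover}.

\section{An overview of the difficulty and of the proof}
Since $\Delta u$ is bounded above, it is a measure of bounded mass. Thus everything rests on the positive part of $\nabla^2u$, and we shall prove that
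\[
 \vol\{\lambda_{\max}(\nabla^2u)>\lambda\}\lesssim\lambda^{-q}\qquad\text{for every }q<2.
\]
The device of proving a superlinear tail for the part of a Hessian with the wrong sign, by working where a paraboloid touches the function, was used by Cassese for rank-one convex integrands \cite[Sections 4 and 5.2]{Cassese}. There the gain comes from a null Lagrangian. Here it comes from Bochner's formula, which bounds the Laplacian of the Gram matrix $G$ of a harmonic chart in $L^1$.

Rescale a ball of radius $1/\lambda$ to unit size. By the second variation formula, $\lambda_{\max}(\nabla^2u(x))$ is controlled by a weighted integral of the curvature along the minimising geodesic which arrives at $x$. In a harmonic chart the curvature is essentially $D^2G$, a singular integral of an $L^1$ function, so we only expect it to lie in weak $L^1$. Such a bound cannot be integrated along geodesics by Fubini's theorem, and Theorem \ref{thm:curv} shows that there is no strong bound to replace it.

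We therefore integrate in time first and perform the Calder\'on--Zygmund decomposition afterwards, in the space of trajectories. This works when the trajectories belong to a flow which is close to the identity in the Lipschitz norm. A geodesic which remains minimising for a further time $\sigma$ lies in the set where the solution of the Hamilton--Jacobi equation is touched from below by a paraboloid of opening $1/\sigma$. On that set its velocity is the gradient of a function with Laplacian $O(1/\sigma)$. The maximal function argument of Crippa and De Lellis \cite{CDL} then gives the required Lipschitz bound for most geodesics, on time intervals much shorter than $\sigma$. Shorter intervals improve this estimate but worsen the curvature estimate, and we balance the two at the end.

\section{The analytic construction}\label{sec:analytic}
In this section $\Delta$ is the Euclidean Laplacian and $\cR_{kl}=\partial_k\partial_l\Delta^{-1}$. A \emph{word of length $j$} is a composition of $j$ of the operators $\cR_{kl}$. It has norm at most one on $L^2$. Derivatives of any fixed order of its symbol on the unit sphere grow polynomially in $j$, so off the diagonal it is given by a kernel $k$ with $|\nabla k(y)|\le C_n^{j+1}|y|^{-n-1}$; see \cite{Stein}. We will also use that, for a compactly supported vector field $V$,
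\begin{equation}\label{eq:divcurl}
 \partial_kV_l=\cR_{kl}\dv V+\sum_i\cR_{ki}(\partial_iV_l-\partial_lV_i).
\end{equation}

Let $\cA=W^{1,2}(0,1)$ and let $\cH$ be its dual, a Hilbert space containing $L^1(0,1)$. With absolute constants,
\[
 \|aa'\|_\cA\lesssim\|a\|_\cA\|a'\|_\cA,\qquad
 \|aF\|_\cH\lesssim\|a\|_\cA\|F\|_\cH,\qquad
 \|F\|_\cH\lesssim\|F\|_{L^1}.
\]
The first lemma says that the weak type estimate survives integration along a flow.

\begin{lemma}\label{lem:flow}
There is $\delta_n>0$ with the following property. Let $\psi:\R^n\to\cA^n$ be $\delta_n$-Lipschitz and put $\phi_t(y)=y+\psi(y)(t)$. If $S$ is a word of length $j$, $f\in C_c^\infty(\R^n)$ and $\theta>0$, then
\[
 \big|\{y:\|t\mapsto Sf(\phi_t(y))\|_\cH>\theta\}\big|\le C_n^{j+1}\,\frac{\|f\|_1}{\theta}.
\]
\end{lemma}
\begin{proof}
For small $\delta_n$, each $\phi_t$ is a $2$-bi-Lipschitz homeomorphism of $\R^n$. By Rademacher's theorem for maps into a Hilbert space, $\|D\phi(y)-I\|_\cA\le C_n\delta_n$ for almost every $y$. In particular $J=\det D\phi$ and $1/J$ are bounded in $\cA$. For $F\in L^2(\R^n\times(0,1))$ define $(S^\phi F)_t=\big(S(F_t\circ\phi_t^{-1})\big)\circ\phi_t$. We first claim that
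\begin{equation}\label{eq:L2flow}
 \|S^\phi F\|_{L^2(\R^n;\cH)}\le 2^j\|F\|_{L^2(\R^n;\cH)}.
\end{equation}
The matrix $W=(\cR_{kl}^\phi F)_{kl}$ is symmetric and has trace $F$. By the chain rule, the rows of $N_t=W_tD\phi_t$ are curl-free. For a matrix field in $L^2$ with curl-free rows, Plancherel's theorem gives
\[
 \|N\|^2=\|\tr N\|^2+\tfrac12\|N-N^\top\|^2.
\]
Apply this to the fields $\int_0^1N_ta_i(t)\,dt$, where $(a_i)$ is an orthonormal basis of $\cA$, and sum over $i$. The identity then holds for the norms of $L^2(\R^n;\cH)$. Since $\|N-W\|\le C_n\delta_n\|W\|$ in that space, we obtain $\|W\|\le\|F\|+C_n\delta_n\|W\|$. This proves \eqref{eq:L2flow} for $j=1$, and the general case follows by composition.

Now let $F_t=J_t\,(f\circ\phi_t)$, so that $\iint|F|=\|f\|_1$ and $(Sf)\circ\phi=S^\phi(F/J)$. Let $\{Q\}$ be the Calder\'on--Zygmund cubes of $y\mapsto\int_0^1|F_t(y)|\,dt$ at height $\theta$. Write $F=F^0+\sum_QF^Q$, where $F^Q_t$ is supported in $Q$ and equals there $F_t$ minus its mean over $Q$. Then $\|F^0(y)\|_{L^1(0,1)}\le2^n\theta$ almost everywhere, so \eqref{eq:L2flow} gives
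\[
 \|S^\phi(F^0/J)\|^2_{L^2(\R^n;\cH)}\le C_n^{j+1}\theta\|f\|_1.
\]
Let $y_Q$ be the centre of $Q$ and $Q^*$ a sufficiently large dimensional dilate of $Q$. For $y\notin Q^*$, a change of variables and the cancellation of $F^Q_t$ give
\[
 S^\phi(F^Q/J)_t(y)=\int_Q\big[k(\phi_ty-\phi_ty')-k(\phi_ty-\phi_ty_Q)\big]F^Q_t(y')\,dy'.
\]
The bracket is at most $C_n^{j+1}\operatorname{diam}(Q)|y-y_Q|^{-n-1}$, uniformly in $t$. Hence
\[
 \sum_Q\int_{\R^n\setminus Q^*}\|S^\phi(F^Q/J)(y)\|_\cH\,dy\le C_n^{j+1}\|f\|_1.
\]
Since $\sum|Q^*|\le C_n\|f\|_1/\theta$, Chebyshev's inequality concludes the proof.
\end{proof}

The equation for the metric has variable coefficients, controlled only in $L^\infty\cap W^{1,2}$. The next lemma reduces it to the constant coefficient case. It is an elementary substitute for Calder\'on's commutator estimate \cite{Calderon}.

\begin{lemma}\label{lem:expand}
Let $w,\nu_1,\nu_2$ and the matrix field $b$ be smooth and compactly supported in $\R^n$, with $|b|\le1/(2n^2)$. Suppose that, for some $e>0$,
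\[
 \Delta w-b^{il}\partial_i\partial_lw=\nu_1+\nu_2,\qquad
 \|\nu_1\|_1+\|\nu_2\|_2^2+\|\nabla b\|_2^2+\|\nabla w\|_2^2\le e.
\]
Then each second derivative of $w$ is a finite sum
\[
 r+\sum_{j\ge0}\sum_{\alpha\in A_j}b_\alpha\,S_\alpha f_\alpha,\qquad
 \|r\|_2^2\le C_ne,\qquad \#A_j\le C_n^{j+1}.
\]
Here, for $\alpha\in A_j$, $b_\alpha$ is a product of $j$ entries of $b$, $S_\alpha$ is a word of length at most $j+1$, and $f_\alpha\in C_c^\infty$ satisfies $\|f_\alpha\|_1\le e$.
\end{lemma}
\begin{proof}
Let $\beta$ be an entry of $b$ and let $\omega$ be the image of $w$ under a word. Taking $V=\beta\nabla\omega$ in \eqref{eq:divcurl} gives
\[
 [\cR_{kl},\beta]\Delta\omega=\partial_k\beta\,\partial_l\omega-\cR_{kl}(\nabla\beta\cdot\nabla\omega)
 -\sum_i\cR_{ki}(\partial_i\beta\,\partial_l\omega-\partial_l\beta\,\partial_i\omega).
\]
Each product of derivatives on the right belongs to $C_c^\infty$ and has $L^1$ norm at most $\|\nabla b\|_2\|\nabla w\|_2\le e$. Let $S$ be a word of length $j+1$. Moving $\beta$ past one letter at a time, we see that $[S,\beta]\cR_{il}\Delta w$ is a sum of at most $C_n(j+1)$ terms $S'f$, where $S'$ has length at most $j+1$ and $\|f\|_1\le e$. Applying $S$ to the equation yields
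\[
 S\Delta w=S\nu_1+S\nu_2+\sum_{i,l}[S,b^{il}]\cR_{il}\Delta w+\sum_{i,l}b^{il}\,S\cR_{il}\Delta w.
\]
Start from $\partial_k\partial_lw=\cR_{kl}\Delta w$ and substitute this identity repeatedly into its own last sum. The first and third terms produce the $b_\alpha S_\alpha f_\alpha$. The terms containing $\nu_2$ have total $L^2$ norm at most $\sum_j2^{-j}\sqrt e$. After $j$ steps the unexpanded part has $L^2$ norm at most $2^{-j}\|\Delta w\|_2$, and we stop when this is below $\sqrt e$. These last two contributions form $r$.
\end{proof}

\section{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:dist}}\label{sec:proof}
The main step is an estimate at unit scale, in which $B_r$ stands for $B_r(z)$.

\begin{proposition}\label{prop:local}
Let $m\ge2$ and let $M$ be complete with $\Ric\ge-(n-1)$. Let $h$ be a harmonic chart on $B_8$ whose Gram matrix satisfies
\begin{equation}\label{eq:energy}
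 \int_{B_8}|G-I|^2+|\nabla G|^2+|\Delta G|\le e.
\end{equation}
Let $T\ge2$, let $o_i$ be finitely many distinct points with $d(\cdot,o_i)\le T$ on $B_8$, and let $u=\min_i\big(d(\cdot,o_i)^2/(2T)+c_i\big)$ with $c_i\in\R$. Then, for some $C=C(n,m)$,
\[
 \vol\{x\in B_1:\lambda_{\max}(\nabla^2u(x))>C\}\le Ce^{1-1/m}.
\]
\end{proposition}

Let us first describe the geodesics involved. For $0\le t\le1$ put
\[
 u_t=\min_i\Big(\frac{d(\cdot,o_i)^2}{2(T-1+t)}+c_i\Big),
\]
so that $u_1=u$. On $B_8$ these functions are $2$-Lipschitz and satisfy $\Delta u_t\le C_n$ in the sense of distributions. Let $X$ be the set of $x\in B_1$ at which the minimum defining $u$ is attained by a single index $i$, with $x$ outside the cut locus of $o_i$. The function $u$ is smooth on $X$. This set has full measure, because away from the cut loci two competing functions have different gradients.

For $x\in X$ let $\gamma_x:[1-T,1]\to M$ be the minimising geodesic from $o_i$ to $x$. We only use its restriction to $[0,1]$, which has speed at most one and lies in $B_2$. For $t<1$ the triangle inequality gives
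\begin{equation}\label{eq:touch}
 u(x)-\frac{d(x,\cdot)^2}{2(1-t)}\le u_t\le\frac{d(\cdot,o_i)^2}{2(T-1+t)}+c_i.
\end{equation}
At $\gamma_x(t)$ both inequalities are equalities, and both outer functions are smooth with gradient $\gamma_x'(t)$. Thus $\gamma_x(t)$ determines $\gamma_x'(t)$, and $x\mapsto\gamma_x(t)$ is injective. By volume comparison its Jacobian is at least $1/C_n$, so
\begin{equation}\label{eq:compress}
 \int_XF(\gamma_x(t))\,d\vol(x)\le C_n\int_{B_2}F\qquad(F\ge0,\ 0\le t\le1).
\end{equation}
On the contact set in \eqref{eq:touch}, the function $u_t$ can be replaced by one with bounded Laplacian. This is a version of the regularisation of Kantorovich potentials by Gigli and Mosconi \cite{GM}; we prove it at the end of the section.

\begin{lemma}\label{lem:reg}
Let $0\le\bar t<1$ and $\Lambda=C_n/(1-\bar t)$, with $C_n$ large enough. There are functions $\tilde u_t\in W^{2,m}(B_5)\cap C^1(B_5)$, $0\le t\le\bar t$, depending continuously on $t$ in the uniform norm, such that
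\[
 |\Delta\tilde u_t|\le\Lambda,\qquad|\nabla\tilde u_t|\le C_n,\qquad
 \nabla\tilde u_t(\gamma_x(t))=\gamma_x'(t)\quad\text{for all }x\in X.
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Since $\vol B_1\le C_n$, we may assume $0<e\le1$. We fix a small $\varepsilon=\varepsilon(n,m)$. The constants in $\lesssim$ may depend on $\varepsilon$, while those denoted by $C_n$ or $C_{n,m}$ do not.

\emph{Step 1: the metric in coordinates.} Take a cutoff $\chi_0$, equal to one on $B_3$ and supported in $B_4$, with bounded gradient and Laplacian. Take a smooth function $0\le\zeta\le1$ of $G$, equal to one for $|G-I|\le2\varepsilon$ and supported in $|G-I|<3\varepsilon$. Put $\chi=\chi_0\zeta(G)$. Construct $\tilde\chi$ in the same way, equal to one on $\supp\chi$ and supported in $B_5\cap\{|G-I|<4\varepsilon\}$. Define
\[
 w=\chi\,(G-I),\qquad b=\tilde\chi\,(I-G).
\]
Through $h$, we regard these as smooth compactly supported matrix fields on $\R^n$. On $\supp\tilde\chi$ the Riemannian and Euclidean norms and volumes are comparable.

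On $\supp\chi$ we have $(\delta^{il}-b^{il})\partial_i\partial_l=\Delta_g$. Writing $Z(G)=\zeta(G)(G-I)$, we get $\Delta_gw=\nu_1+\nu_2$, where
\[
 \nu_1=\chi_0\Delta_gZ(G),\qquad\nu_2=2\langle\nabla\chi_0,\nabla Z(G)\rangle+Z(G)\Delta_g\chi_0.
\]
We have $|\nu_1|\lesssim|\Delta G|+|\nabla G|^2$ and $|\nu_2|+|\nabla w|+|\nabla b|\lesssim|\nabla G|+|G-I|$. By \eqref{eq:energy}, Lemma \ref{lem:expand} applies to every entry of $w$, with a fixed multiple of $e$ in place of $e$. Below, $\alpha$ runs over the terms of all the resulting expansions, and $r$ is the sum of the absolute values of their remainders.

Write $y_x(t)=h(\gamma_x(t))$, and let $X_0$ be the set of $x\in X$ such that
\begin{equation}\label{eq:X0}
 |G(x)-I|\le\frac\varepsilon2,\qquad\int_0^1|\nabla G|^2(\gamma_x(t))\,dt\le\frac{\varepsilon^2}4,\qquad\int_0^1r(y_x(t))^2\,dt\le1.
\end{equation}
The first two conditions force $|G-I|\le\varepsilon$ along $\gamma_x$, so that $\chi=\tilde\chi=1$ near this curve. For such $x$, \eqref{eq:compress} takes the form
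\begin{equation}\label{eq:compress2}
 \int F(y_x(t))\,d\vol(x)\le C_n\int_{\R^n}F\qquad(F\ge0).
\end{equation}
By \eqref{eq:energy}, \eqref{eq:compress}, \eqref{eq:compress2} and Chebyshev's inequality, $\vol(X\setminus X_0)\lesssim e$.

\emph{Step 2: the velocity field.} Let $K=\lceil e^{-1/m}\rceil$. For $k\ge K$ set $t_k=1-(K/k)^3$ and $I_k=[t_k,t_{k+1}]$. These intervals partition $[0,1)$. If $\Lambda_k$ is the constant of Lemma \ref{lem:reg} for $\bar t=t_{k+1}$, then
\begin{equation}\label{eq:intervals}
 |I_k|\le3K^3/k^4,\qquad\Lambda_k|I_k|\lesssim1/k.
\end{equation}
Fix $k$. For $t\in I_k$, consider the compactly supported field on $\R^n$ given by
\[
 \xi_t^i=\chi\,\langle\nabla h^i,\nabla\tilde u_t\rangle=\chi\,G^{il}\partial_l\tilde u_t.
\]
It belongs to $W^{1,m}\cap C^0$, and $y_x'(t)=\xi_t(y_x(t))$ for $x\in X_0$. As $\nabla\tilde u_t$ is bounded,
\[
 D\xi_t=\chi\,G\,D^2\tilde u_t+\mathcal E,\qquad|\mathcal E|\lesssim(1+|\nabla G|)\mathbf 1_{\supp\chi}.
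\]
The first term has trace $\chi\Delta_g\tilde u_t$, and it is almost symmetric because $|G-I|\le3\varepsilon$. Therefore
\[
 |\dv\xi_t|\le\Lambda_k\chi+C_n|\mathcal E|,\qquad|D\xi_t-D\xi_t^\top|\le C_n\varepsilon|D\xi_t|+C_n|\mathcal E|.
\]
Equip $L^m+L^2$ with the norm
\[
 \|f\|_*=\inf\big\{\Lambda_k^{-1}\|f_1\|_m+e^{-1/2}\|f_2\|_2:f=f_1+f_2\big\},
\]
which is monotone in $|f|$. The operators $\cR_{il}$ and the Hardy--Littlewood maximal operator are bounded for this norm, with constant $C_{n,m}$. Hence \eqref{eq:divcurl} gives $\|D\xi_t\|_*\le C+C_{n,m}\varepsilon\|D\xi_t\|_*$, and the last term can be absorbed.

Let $F_t$ be the maximal function of $|D\xi_t|$. It is lower semicontinuous in $(t,y)$, since $\xi_t$ is weakly continuous in $W^{1,m}$, and it satisfies $\|F_t\|_*\lesssim1$. Write $F_t\le f_1+f_2$ with $f_1,f_2\ge0$, $\|f_1\|_m\lesssim\Lambda_k$ and $\|f_2\|_2^2\lesssim e$. Considering which of the two terms is larger, we obtain for every $\tau>0$
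\[
 \int_{\{F_t>\tau\}}F_t^2\lesssim e+\Lambda_k^m\tau^{2-m}.
\]
Let $X_k$ be the set of $x\in X_0$ with
\begin{equation}\label{eq:Xk}
 |I_k|\int_{I_k}F_t(y_x(t))^2\,dt\le2\varepsilon^2.
\end{equation}
Values of $F_t$ below $\tau=\varepsilon/|I_k|$ contribute at most $\varepsilon^2$ to the left side. So \eqref{eq:compress2} and \eqref{eq:intervals} give
\begin{equation}\label{eq:loss1}
 \vol(X_0\setminus X_k)\lesssim|I_k|^2e+(\Lambda_k|I_k|)^m\lesssim|I_k|^2e+k^{-m}.
\end{equation}

\emph{Step 3: extension to a flow.} Since $\xi_t$ is continuous, the standard inequality
\[
 |\xi_t(y)-\xi_t(y')|\le C_n\big(F_t(y)+F_t(y')\big)|y-y'|
\]
holds for all $y,y'$. Let $x,x'\in X_k$. By \eqref{eq:Xk} and Gronwall's lemma, $|y_x-y_{x'}|\le2|y_x(t_k)-y_{x'}(t_k)|$ on $I_k$, and consequently
\[
 |I_k|\int_{I_k}|y_x'-y_{x'}'|^2\,dt\le C_n\varepsilon^2|y_x(t_k)-y_{x'}(t_k)|^2.
\]
Thus the map sending $y_x(t_k)$ to the curve $s\mapsto y_x(t_k+s|I_k|)-y_x(t_k)$ is $C_n\varepsilon$-Lipschitz from a subset of $\R^n$ to the Hilbert space $\cA^n$. By Kirszbraun's theorem it extends to $\R^n$ with the same constant. We obtain a flow $\phi$ as in Lemma \ref{lem:flow}, with
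\[
 \phi_s(y_x(t_k))=y_x(t_k+s|I_k|)\qquad(x\in X_k,\ 0\le s\le1).
\]
Put $\theta_k=k^2/K^2$. For a sufficiently large dimensional constant $L$, Lemmas \ref{lem:flow} and \ref{lem:expand} show that the inequalities
\begin{equation}\label{eq:good}
 \|s\mapsto S_\alpha f_\alpha(\phi_s(y))\|_\cH\le L^j\theta_k\qquad(j\ge0,\ \alpha\in A_j)
\end{equation}
all hold outside a set of $y$ of measure $\lesssim\sum_j(C_n/L)^je/\theta_k\lesssim e/\theta_k$. Let $X_k'$ be the set of $x\in X_k$ such that \eqref{eq:good} holds at $y=y_x(t_k)$, and let $X'=\bigcap_{k\ge K}X_k'$. By \eqref{eq:compress2} and \eqref{eq:loss1},
\[
 \vol(B_1\setminus X')\lesssim e+\sum_{k\ge K}\Big(|I_k|^2e+k^{-m}+\frac{eK^2}{k^2}\Big)\lesssim K^{1-m}+Ke\lesssim e^{1-1/m}.
\]

\emph{Step 4: the second variation.} It remains to bound $\nabla^2u$ from above at $x\in X'$. Let $E$ be a parallel unit field along $\gamma=\gamma_x$, and let $\gamma^s(t)=\exp_{\gamma(t)}(stE(t))$. Then $u(\gamma^s(1))\le u_0(\gamma(0))+\frac12\int_0^1|\partial_t\gamma^s|^2dt$, with equality at $s=0$. Hence
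\begin{equation}\label{eq:index}
 \nabla^2u(x)[E,E]\le1-\int_0^1t^2\Rm(E,\gamma',\gamma',E)\,dt.
\end{equation}
In coordinates, $\Rm$ is linear in the second derivatives of the metric, up to a term quadratic in its first derivatives. As $w=G-I$ near $\gamma$, the integrand is a finite sum of terms $c(t)\,\partial^2w(y_x(t))$, plus $O(|\nabla G|^2)$. Here $\partial^2w$ is a second derivative of an entry of $w$, and $c$ is a smooth function of $t$, $G$ and the coordinates of $E$ and $\gamma'$. The equations of parallel transport give $|c|\lesssim1$ and $|c'|\lesssim1+|\nabla G|$.

Insert the expansion of Lemma \ref{lem:expand}. By \eqref{eq:X0}, the terms $r$ and $|\nabla G|^2$ contribute a bounded amount to \eqref{eq:index}. After reparametrising $I_k$ affinely by $[0,1]$, \eqref{eq:X0} also gives $\|c\|_\cA\lesssim1$ and $\|b\circ y_x\|_\cA\le C_n\varepsilon$. So \eqref{eq:good} yields
\[
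 \sum_j\sum_{\alpha\in A_j}\Big|\int_{I_k}c\,(b_\alpha S_\alpha f_\alpha)(y_x(t))\,dt\Big|
 \lesssim|I_k|\theta_k\sum_j(C_nL\varepsilon)^j\lesssim\frac K{k^2},
\]
provided $\varepsilon$ is small. The sum over $k\ge K$ is bounded, and therefore $\lambda_{\max}(\nabla^2u(x))\lesssim1$.
\end{proof}

To apply the proposition we need charts with small total energy at any prescribed scale. This is where noncollapsing enters. The renormalisation of harmonic functions from one scale to another which we use for it is due to Cheeger, Jiang and Naber \cite[Section 7]{CJN}.

\begin{lemma}\label{lem:cover}
Assume \eqref{eq:hyp}. Let $0<\eta<1/10$ and $0<\ell\le1/8$, and let $\{z_j\}$ be an $\ell$-separated subset of $B_R(p)$. After discarding at most $C\ell^{2-n-\eta}$ indices, there are harmonic charts on the balls $B_{8\ell}(z_j)$ whose energies $e_j$, computed as in \eqref{eq:energy} for the metric $\ell^{-2}g$, satisfy
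\[
 \sum_je_j\le C\ell^{2-n-5\eta},\qquad C=C(n,v,R,\eta).
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume $q>1$. Suppose first that $Y$ is finite. Given $0<\ell\le1/8$, choose a maximal $\ell$-separated set $\{z_j\}\subset B_R(p)$. It has $\lesssim\ell^{-n}$ elements. In the metric $\ell^{-2}g$, the function $u/(3R\ell)$ has the form required in Proposition \ref{prop:local} around each $z_j$, with $T=3R/\ell$. Scaling back and using Lemma \ref{lem:cover} and H\"older's inequality, we find
\[
 \vol\{x\in B_R(p):\lambda_{\max}(\nabla^2u)>3RC/\ell\}
 \lesssim\ell^{2-\eta}+\ell^n\sum_je_j^{1-1/m}\lesssim\ell^{(2-5\eta)(1-1/m)}.
\]
Choose $\eta$ and $m$ so that the last exponent exceeds $q$. Then $\Theta=\max(\lambda_{\max}(\nabla^2u),0)$ is bounded in $L^q(B_R(p))$. As $M$ is smooth, $u$ is locally semiconcave, with some uncontrolled constant. So the singular part of its Hessian is nonpositive, and $\nabla^2u\le\Theta g$ as distributions.

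For general $Y$, the function $u$ is a locally uniform limit of minima over finite subsets of $Y$. The inequality passes to the limit, with $\Theta$ a weak limit in $L^q$.

Finally, $\Theta g-\nabla^2u$ is a positive semidefinite measure, so it is dominated by its trace and $|\nabla^2u|\le2n\Theta+|\Delta u|$. On $B_{2R}(p)$ we have $|\nabla u|\le C$ and $\Delta u\le C$. Testing the positive measure $C-\Delta u$ against a Lipschitz cutoff gives $|\Delta u|(B_R(p))\lesssim1$.
\end{proof}

We now return to the two lemmas.

\begin{proof}[Proof of Lemma \ref{lem:reg}]
Let $D=B_7$. Since $h$ is a nonconstant harmonic map on $B_8$, this last ball is not all of $M$, and $\|\nabla\cdot\|_2$ is a norm on $H_0^1(D)$. Let $\tilde u_t$ minimise
\[
 \omega\mapsto\int_D\tfrac12|\nabla\omega|^2+\Lambda|\omega-u_t|\qquad\text{over }u_t+H_0^1(D).
\]
Then $\Delta\tilde u_t=\Lambda\sigma_t$, where $|\sigma_t|\le1$ and $\sigma_t=\operatorname{sgn}(\tilde u_t-u_t)$ wherever $\tilde u_t\ne u_t$. Elliptic regularity gives $\tilde u_t\in W^{2,m}_{\rm loc}\cap C^1$. As $\Delta u_t\le\Lambda$, testing with $(\tilde u_t-u_t)_+$ shows that $\tilde u_t\le u_t$. Similarly, if $\omega\le u_t$ is Lipschitz and $\Delta\omega\ge-\Lambda$ on $D$, testing with $(\omega-\tilde u_t)_+\in H_0^1(D)$ shows that $\omega\le\tilde u_t$.

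By Laplacian comparison we may take for $\omega$ the left side of \eqref{eq:touch}. So $\tilde u_t$ also lies between the outer functions in \eqref{eq:touch}, and $\nabla\tilde u_t(\gamma_x(t))=\gamma_x'(t)$.

Next, let $c$ be a dimensional constant such that $\Delta d(\cdot,y)^2\le c$ on $D$ for all $y\in D$. Since $u_t$ is $2$-Lipschitz, we may take $\omega=u_t(y)-c/\Lambda-\Lambda d(\cdot,y)^2/c$. This gives $0\le u_t-\tilde u_t\le c/\Lambda$. The gradient estimate on balls of radius $1/\Lambda$ now yields $|\nabla\tilde u_t|\le C_n$ on $B_5$.

Finally, let $a=\sup_D|u_t-u_s|$. On the set $\{\tilde u_t>\tilde u_s+a\}$ we have $\sigma_t\ge\sigma_s$. Testing with $(\tilde u_t-\tilde u_s-a)_+$ shows that this set is empty, which proves the continuity in $t$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cover}]
The canonical Reifenberg theorem \cite[Theorem 7.10]{CJN}, rescaled, provides $\delta=\delta(n,\eta)\le1/16$ with the following property. If $\rho\le\delta$ and $B_{16\rho}(y)$ is within Gromov--Hausdorff distance $\delta\rho$ of the Euclidean ball of the same radius, then there is a harmonic chart $h$ on $B_{4\rho}(y)$ with
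\begin{equation}\label{eq:reif}
 \rho^{-\eta}d(x,x')^{1+\eta}\lesssim|h(x)-h(x')|\lesssim d(x,x').
\end{equation}
Let $\rho(y)$ be the largest dyadic number $\rho\le\delta$ for which this closeness holds.

Let $\mathcal S_{\eta',r}$ be the set of $y$ such that no ball $B_s(y)$ with $r\le s\le1$ is $\eta's$-close to the ball of radius $s$ about a vertex of a metric cone splitting off $\R^{n-1}$. Cheeger and Naber \cite[Section 1]{ChN} proved that, under \eqref{eq:hyp}, the $r$-neighbourhood of $\mathcal S_{\eta',r}\cap B_R(p)$ has volume at most $C(n,v,R,\eta')r^{2-\eta'}$. A tangent cone of a noncollapsed limit which splits off $\R^{n-1}$ is $\R^n$ \cite{CC97}. So, by compactness, if $\eta'\le\eta$ is small enough, then every $y\in B_R(p)\setminus\mathcal S_{\eta',r}$ has $\rho(y)\ge\delta r/32$. It follows that
\begin{equation}\label{eq:count}
 \text{every $\rho$-separated subset of }\{y\in B_R(p):\rho(y)\le8\rho\}\text{ has }\lesssim\rho^{2-n-\eta}\text{ points.}
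\end{equation}
We discard the indices with $\rho(z_j)\le8\ell$. For each dyadic $\rho\in(8\ell,\delta]$, we cover $\{z_j:\rho(z_j)=\rho\}$ by $\lesssim\rho^{2-n-\eta}$ balls $B_\rho(y)$ centred in this set.

Fix one such ball and its chart $h$. By Bochner's formula
\[
 \Delta G^{il}=2\langle\nabla^2h^i,\nabla^2h^l\rangle+2\Ric(\nabla h^i,\nabla h^l),
\]
so the matrix $\Delta G+2(n-1)G$ is positive semidefinite, with trace at least $2|\nabla^2h|^2$. Test this trace against a cutoff. Since $|\nabla h|\lesssim1$, we get
\begin{equation}\label{eq:bochner}
 \int_{B_{2\rho}(y)}|\nabla G|^2+|\Delta G|\lesssim\rho^{n-2}.
\end{equation}
Let $z_j\in B_\rho(y)$, and let $\bar G_j$ be the mean of $G$ on $B_{8\ell}(z_j)\subset B_{2\rho}(y)$. By \eqref{eq:reif}, the open set $h(B_{4\ell}(z_j))$ contains a ball of radius $\gtrsim\ell^{1+\eta}$ about $h(z_j)$. Hence, for each unit vector $a$, the supremum of $|\nabla(a\cdot h)|$ on $B_{4\ell}(z_j)$ is $\gtrsim\ell^\eta$. The mean value inequality gives $\bar G_j\gtrsim\ell^{2\eta}I$.

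In the metric $\ell^{-2}g$, the chart $\ell^{-1}\bar G_j^{-1/2}h$ has Gram matrix $\bar G_j^{-1/2}G\,\bar G_j^{-1/2}$, whose mean is $I$. By the Poincar\'e inequality, its energy satisfies
\[
 e_j\lesssim\ell^{2-n-4\eta}\int_{B_{8\ell}(z_j)}|\nabla G|^2+|\Delta G|.
\]
The balls $B_{8\ell}(z_j)$ have bounded overlap, so \eqref{eq:bochner} gives
\[
 \sum_je_j\lesssim\ell^{2-n-4\eta}\sum_{\rho>8\ell}\rho^{2-n-\eta}\rho^{n-2}\lesssim\ell^{2-n-5\eta}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dist}]
Let $u=d_p^2/2$ and $0<r\le1$. By volume comparison, $r^{-2}g$ satisfies \eqref{eq:hyp} with $v/C_n$ in place of $v$. So Theorem \ref{thm:main} gives $\nabla^2u\le\Theta_rg$ on $B_r(p)$, with
\[
 \int_{B_r(p)}\Theta_r^q+|\nabla^2u|(B_r(p))\lesssim r^n.
\]
Away from $p$ we have $\nabla^2d_p=(\nabla^2u-\nabla d_p\otimes\nabla d_p)/d_p$. Thus the annulus $B_r(p)\setminus B_{r/2}(p)$ contributes $O(r^{n-1})$ to the mass and $O(r^{n-q})$ to $\int\Theta^q$. Both are summable over dyadic $r$. There is no contribution at $p$, because $\nabla d_p$ is bounded and $n\ge2$.
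\end{proof}

\section{An application to limit spaces}\label{sec:limit}
Let $(\mathsf X,d,o)$ be a pointed Gromov--Hausdorff limit of manifolds $(M_i,p_i)$ satisfying \eqref{eq:hyp}, equipped with its $n$-dimensional Hausdorff measure. Following \cite{Gigli}, a \emph{test function} is a bounded Lipschitz function $f\in W^{1,2}$ with $\Delta f\in W^{1,2}$. For such $f$ one has $|\nabla f|^2\in W^{1,2}$. The distributional Hessian of a locally Lipschitz function $u$ in the direction $\nabla f$ acts on compactly supported Lipschitz functions $\psi$ by
\[
 \mathbf H_u[f](\psi)=-\int\langle\nabla u,\nabla f\rangle\dv(\psi\nabla f)+\tfrac12\psi\langle\nabla u,\nabla|\nabla f|^2\rangle.
\]

\begin{proposition}
Let $u=d(\cdot,o)^2/2$. For every compactly supported test function $f$, the functional $\mathbf H_u[f]$ is a Radon measure, with mass at most $C(n,v,R)\Lip(f)^2$ on $B_R(o)$.
\end{proposition}
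\begin{proof}
Let $\supp\psi\subset B_R(o)$. Approximate $f$ and $\psi$ uniformly by functions $f_i,\psi_i$ on $M_i$ with uniformly bounded supports and comparable Lipschitz constants, such that $\sup|\psi_i|\le\sup|\psi|$ and $\supp\psi_i\subset B_{2R}(p_i)$. Let $P_t$ be the heat flow, $0<t\le1$, and put $u_i=d_{p_i}^2/2$. As $\Lip(P_tf_i)\lesssim\Lip(f)$, Theorem \ref{thm:main} gives
\[
 |\mathbf H_{u_i}[P_tf_i](\psi_i)|\lesssim\Lip(f)^2\sup|\psi|.
\]
We pass to the limit using the stability theory of \cite{AH}. The functions $P_tf_i$ converge strongly in $W^{1,2}$ and their Laplacians converge strongly in $L^2$. By Bochner's formula, $|\nabla P_tf_i|^2$ is bounded in $W^{1,2}$, so it converges weakly there. The $u_i$ converge strongly in $W^{1,2}_{\rm loc}$, because $|\nabla u_i|=d_{p_i}$. Thus each term of $\mathbf H_{u_i}[P_tf_i](\psi_i)$ pairs a strongly convergent factor with a weakly convergent one, and the inequality holds for $\mathbf H_u[P_tf](\psi)$. The same convergences hold for $P_tf$ as $t\to0$, which concludes the proof.
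\end{proof}

\begin{remark}
The proof of Theorem \ref{thm:main} uses smoothness in \eqref{eq:index}. We make no claim about noncollapsed $\mathrm{RCD}$ spaces which are not limits of manifolds.
\end{remark}

\section{Some separations between Ricci and sectional curvature bounds}\label{sec:examples}
Under a lower bound on the sectional curvature, $\Theta$ can be taken constant and no volume hypothesis is needed. We now show that both features are lost under a lower Ricci bound, and then turn to $Q_3$.

\subsection{The exponent and the volume hypothesis}
\begin{proof}[Proof of Proposition \ref{prop:sharp}(1)]
By taking products with flat tori, we may assume $n=3$. For small $s>0$ let $\kappa=(\log s)^{-2}$. On $\R^2\times\R/\mathbb Z$ consider $g=dr^2+a(r)^2d\theta^2+b(r)^2dz^2$, where for $r\le3$
\[
 a''=-\frac{16\kappa\,a}{r^2+s^2},\quad a(0)=0,\ a'(0)=1,\qquad
 ab'=-\frac{\kappa r^2}{r^2+s^2},\quad b(0)=1.
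\]
The metric is smooth, since $a$ is odd and $b$ is even. As $\kappa\log(1/s)\to0$, both $a'$ and $b$ tend uniformly to $1$ when $s\to0$. In particular $r/2\le a\le r$, $0<a'\le1$ and $1/2\le b\le1$. It follows that
\[
 |a'b'/a|\le\frac{4\kappa}{r^2+s^2},\qquad|b''|=\Big|\frac{(ab')'-a'b'}a\Big|\le\frac{8\kappa}{r^2+s^2}.
\]
Hence the three Ricci eigenvalues
\[
 -\frac{a''}a-\frac{b''}b,\qquad-\frac{a''}a-\frac{a'b'}{ab},\qquad-\frac{(ab')'}{ab}
\]
are nonnegative. On $[2,3]$ we have $(a,b)\to(r,1)$ in $C^2$, so we can interpolate there to the flat metric. The resulting complete manifolds satisfy \eqref{eq:hyp} with a fixed $v$.

Take $Y=\{r=1\}$ and $f=0$ in Theorem \ref{thm:main}, so that $u=(1-r)^2/2$. In the unit direction of $\partial_z$, the Hessian of $u$ equals $-(1-r)b'/b$. This is $\gtrsim\kappa/s$ on $\{s<r<2s\}$, a set of volume comparable to $s^2$. Thus $\int\Theta^q\gtrsim\kappa^qs^{2-q}$, which is unbounded if $q>2$.
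\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sharp}(2)]
We use a doubly warped product of the kind introduced by Nabonnand \cite{Nab}. Let $0<\kappa\le1/10$ and $\kappa'=\kappa+3\kappa^2$. On $\R^3\times S^2$ set
\[
 g=dr^2+a^2g_{S^2}+b^2g_{S^2},\qquad a=r(1+r^2)^{(\kappa'-1)/2},\quad b=(1+r^2)^{-\kappa/2}.
\]
The radial Ricci curvature is
\[
 -\frac{2a''}a-\frac{2b''}b=2\,\frac{3(1-\kappa')+\kappa+(\kappa'-\kappa'^2-\kappa-\kappa^2)r^2}{(1+r^2)^2}\ge0.
\]
The other two eigenvalues are
\[
 \frac{1-a'^2}{a^2}-\frac{a''}a-\frac{2a'b'}{ab},\qquad
 \frac1{b^2}-\Big(\frac{b'}b\Big)^2-\frac{b''}b-\frac{2a'b'}{ab}.
\]
They are nonnegative, since $0\le a'\le1$, $a''\le0$, $b'\le0$, $b\le1$ and $(b'/b)^2+b''/b\le1$.

Now pass to the metric $T^{-2}g$, put $\tau=r/T$, and choose $p$ with $\tau(p)=1$. As $T\to\infty$ the fibres shrink to points, so $u=d_p^2/2$ converges uniformly to $(1-\tau)^2/2$ on $\{\tau\le2\}\supset B_1(p)$. On this set the normalised volume has limiting density proportional to $\tau^{6\kappa^2}$, with smooth convergence on compact subsets of $\{\tau>0\}$.

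The trace of $\nabla^2u$ over the second sphere is the Laplacian of $u$ along that sphere, which integrates to zero, plus $2\,\partial_\tau(\log b)\,\partial_\tau u$. Moreover $\partial_\tau\log b\to-\kappa/\tau$. Test this trace against $\chi(\tau)$, where $\chi\in C_c^\infty(0,1)$ and $0\le\chi\le1$, and integrate by parts to pass to the limit. With an absolute constant,
\[
 \liminf_{T\to\infty}\frac{|\nabla^2u|(B_1(p))}{\vol B_1(p)}\gtrsim\kappa\int_0^1\chi(\tau)(1-\tau)\tau^{6\kappa^2-1}\,d\tau.
\]
The supremum of the right side over $\chi$ is comparable to $1/\kappa$, and $\kappa$ is arbitrarily small.
\end{proof}

\subsection{The curvature tensor}
We use a staircase laminate, in the manner of the proof of Ornstein's non-inequality by Conti, Faraco and Maggi \cite{CFM}. The point is that in dimension at least four there are two ways of oscillating the metric which produce the same Ricci tensor but different curvature tensors.

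\begin{proof}[Proof of Theorem \ref{thm:curv}]
Let $\cL k$ be the linearisation of the curvature tensor at the flat metric $g_0$, in the direction of a symmetric tensor $k$. Let $P_{ij}$ be the algebraic curvature tensor whose only nonzero component, up to symmetries, is sectional curvature one on $e_i\wedge e_j$. Then
\begin{equation}\label{eq:wave}
 \cL\Big(-2\omega(x_i)\sum_{j\ne i}c_j\,dx_j^2\Big)=\omega''(x_i)\sum_{j\ne i}c_jP_{ij}.
\end{equation}
Put $V_i=\operatorname{span}\{P_{ij}:j\ne i\}$ and
\[
 P(\mu,\alpha,\beta)=\mu\sum_{j>1}P_{1j}+(\alpha-\beta)(P_{13}-P_{14})+\beta(P_{23}-P_{24}).
\]
The Ricci contraction of this tensor is $\diag((n-1)\mu,\mu,\mu+\alpha,\mu-\alpha,\mu,\dots,\mu)$, which is nonnegative when $|\alpha|\le\mu$. Changing $(\mu,\alpha)$ moves $P$ in a direction of $V_1$. Adding the same number to $\alpha$ and $\beta$ moves it in a direction of $V_2$.

Fix a positive integer $N$. We define a martingale starting at $(1,0,0)$, with at most $N^2$ rounds. At the start of round $i\ge0$ we will have $(\mu,\alpha)=2^i(1,\sigma_i/(2N))$, where $\sigma_i$ is a simple random walk and $|\sigma_i|<2N$. The round consists of two independent fair choices:
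\begin{enumerate}
\item add $2^i(\sigma_{i+1}-\sigma_i)/(2N)=\pm2^i/(2N)$ to both $\alpha$ and $\beta$;
\item multiply $(\mu,\alpha)$ by $2$ or by $0$, leaving $\beta$ unchanged.
\end{enumerate}
We stop after the round if $\mu=0$ or $|\sigma_{i+1}|=2N$. All states satisfy $|\alpha|\le\mu$. By Kolmogorov's inequality, round $i<N^2$ is played with probability at least $\frac34\,2^{-i}$. If it is played, the conditional mean of $|\beta|$ after the first choice is at least $2^i/(2N)$, and the second choice gives $\mu=0$ with probability $1/2$. Hence the final state satisfies
\[
 \mathbb E|\beta|\ge N^2\cdot\frac34\cdot\frac12\cdot\frac1{2N}=\frac{3N}{16}.
\]

We realise this martingale one splitting at a time, starting from $k=0$. Suppose that $P(1,0,0)+\cL k$ equals a constant $P$ on an open subset $O$ of the torus, and that $P$ is to be split into $P\pm D$, with $D=\sum_{j\ne i}c_jP_{ij}\in V_i$. Choose $\chi\in C_c^\infty(O)$ with $0\le\chi\le1$ and $\chi=1$ on most of $O$. Choose a smooth $1$-periodic $\omega$ with $|\omega''|\le1$, such that $\omega''$ takes each of the values $\pm1$ on intervals filling almost half of the period. For a large integer $\lambda$, add $-2\chi\lambda^{-2}\omega(\lambda x_i)\sum_{j\ne i}c_j\,dx_j^2$ to $k$. By \eqref{eq:wave}, the new value on $O$ is
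\[
 P+\chi\,\omega''(\lambda x_i)D+O(1/\lambda),
\]
and it is exactly $P\pm D$ on two open sets, each filling almost half of $O$. We continue on these sets. After finitely many steps, carried out with small enough errors, we obtain a smooth periodic $k$ with
\[
 \Ric(\cL k)\ge-n,\qquad\int|\cL k|\ge N/8.
\]
The first inequality holds because $P(1,0,0)+\cL k$ stays close to the convex set $\{P(\mu,\alpha,\beta):|\alpha|\le\mu\}$. The second holds because $\beta$ is the component of $\cL k$ on $e_2\wedge e_3$.

Finally, set $g_N=g_0+N^{-1/2}\lambda^{-2}k(\lambda x)$. As the integer $\lambda$ tends to infinity, $g_N-g_0$ tends to zero in $C^1$ and stays bounded in $C^2$. So $\Rm_{g_N}-N^{-1/2}(\cL k)(\lambda x)$ tends uniformly to zero. For $\lambda=\lambda(N)$ large enough we obtain $\|g_N-g_0\|_{C^1}\le1/N$, $\Ric_{g_N}\ge-2nN^{-1/2}$ and $\int|\Rm_{g_N}|\ge N^{1/2}/16$.
\end{proof}

\end{document}
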